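# Every unstable NIP theory interprets an infinite linear order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unstable definable set in an NIP theory has an infinite definable linearly ordered quotient. This answers a long-standing question of Shelah and Hrushovski.

## 1. Introduction

NIP structures are expected to be built from stable pieces and linear orders. On the stable side, Haskel and Pillay [HP] constructed maximal stable quotients of type-definable groups, and Krupiński and Portillo [KP] did the same for invariant types. In the examples computed in [KP], the fibres of the maximal stable quotient are linear orders.

Must a linear order be present whenever stability fails? This question is attributed in [Si3] to Shelah and Hrushovski. It also appears in [SS] and, as a conjecture, in [Rz]. To my knowledge, the best previous results for an unstable NIP theory $T$ are the following.

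* $T$ defines a partial order with infinite chains (Shelah [Sh]).
* Some NIP expansion of $T$ interprets an infinite linear order (Chernikov and Simon [CS]).
* $T$ has a $\bigvee$-definable linear quasi-order with infinitely many classes. So if $T$ is $\omega$-categorical, it interprets an infinite linear order (Simon [Si3]).

We answer the question in general. "Definable" means definable with parameters in a monster model of $T^{eq}$.

**Theorem.** *Let $T$ be NIP and let $X$ be an unstable definable set. Then $X$ carries a definable linear quasi-order with infinitely many classes.*

**Corollary.**

1. *A complete theory is unstable if and only if it has the independence property or interprets an infinite linear order.*
2. *In an NIP theory, a definable set is stable if and only if it has no infinite definable linearly ordered quotient.*
3. *An NIP theory is stable if and only if it is hereditarily G-compact, that is, every structure interpretable in one of its models has a G-compact theory.*

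Items 1 and 2 are immediate. For item 3, stable theories are hereditarily G-compact, and Rzepecki [Rz] proved that a theory interpreting an infinite linear order is not.

The following example guides the proof. Consider points and half-planes in the real plane. Each interval of slopes gives a partial order on points. If the intervals are disjoint, two points are comparable in almost all of these orders. Along an edge of a suitable strip, many of the orders also agree, and so become linear.

Sections 3 and 4 construct such a family of partial orders from an arbitrary unstable formula. Sections 5 and 6 construct the edge, as a definable closed set of types, and extract a linear order from it. The type-definable closed sets below are the Ind-definable partial types of [Si2]. Maximizing the number of cuts, in Section 6, is in the spirit of [Si3].

## 2. Conventions and tools

Assume that $T$ is NIP. Fix $X$ and a formula $R(x,y)$ with the order property for $x\in X$, and name their parameters. We regard $R$ as $\{0,1\}$-valued. Say that $y$ *separates* $x$ and $x'$ if $R(x,y)\ne R(x',y)$.

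Let $V$ be a set of tuples $y$. A sequence $(x_0,\dots,x_n)$ in $X$ is a *$V$-ladder* if there are $\epsilon\in\{0,1\}$ and *witnesses* $y_0,\dots,y_{n-1}\in V$ with
$$R(x_i,y_l)=\epsilon\iff i\le l .$$
An infinite sequence is a $V$-ladder if its finite subsequences are. If $V$ is type-definable, compactness then gives a single $\epsilon$ and a witness for each cut. Subsequences and reversals of ladders are ladders.

Write $x\le_Vx'$ if $R(x,y)\le R(x',y)$ for all $y\in V$. This is a quasi-order, and every strictly monotone sequence is a $V$-ladder.

A *box of width $K$* in $I^s$ is a product of $s$ subsets of $I$ of size $K$. When $s=0$, the single point counts as a box of every width.

We use the Sauer–Shelah lemma and three other standard facts.

**Fact 2.1** (see [Si1]). Every formula $\varphi(w,z)$ has a *bound* $C$: it shatters no set of more than $C$ tuples $w$, and for each indiscernible sequence $(w_j)$ and each $b$, the set $\{j:\varphi(w_j,b)\}$ is a union of at most $C$ convex sets. If the index order is dense, this set therefore has at most $C$ elements or contains an open interval.

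**Fact 2.2** (product Ramsey theorem [GRS]). Fix $s,h,K$ and a finite number of colours. If the width-$h$ sub-boxes of a sufficiently wide box are coloured, then some sub-box of width $K$ has all its width-$h$ sub-boxes of one colour.

**Fact 2.3** ([Ho, Lemma 6.7.9]). For every $n$ there is $H$ with the following property. Let $x_\eta$ $(\eta\in2^H)$ and $y_\tau$ $(\tau\in2^{<H})$ be such that $y_\tau$ separates $x_\eta$ and $x_{\eta'}$ whenever $\eta$ extends $\tau0$ and $\eta'$ extends $\tau1$. Then some $n$ of the $x_\eta$ form a ladder with witnesses among the $y_\tau$.

### Closed sets of types

We identify a definable set with the corresponding clopen set of global types. A closed set $\Omega$ of global types is *type-definable* (respectively *definable*) over a small set $A$ if, for every formula $\varphi(x,z)$, the set
$$\{b:\varphi(x,b)\text{ meets }\Omega\}$$
is type-definable (respectively definable) over $A$.

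By compactness, deleting from the type space all members of some $A$-definable families of definable sets leaves a closed set that is type-definable over $A$. The closure of the union of a uniformly definable family of closed sets is definable.

The *$\psi$-type* of $p$ is $\{b:\psi(x,b)\in p\}$. Let $\partial_\psi\Omega$ be the set of $p\in\Omega$ such that every neighbourhood of $p$ in $\Omega$ has infinitely many $\psi$-types. This operation is monotone in $\Omega$.

**Lemma 2.4.** *Let $\Omega$ be type-definable over $A$, and let the formulas $\psi,\psi_i$ be over $A$.*

1. *$\partial_\psi\Omega$ is type-definable over $A$.*
2. *If $\partial_\psi\Omega=\emptyset$, then $\Omega$ has finitely many $\psi$-types, and each is a definable set.*
3. *If a definable set $U$ meets $\partial_{\psi_h}\cdots\partial_{\psi_1}\Omega$, then $U\cap\Omega$ contains an infinite sequence of types whose $\psi_i$-types are pairwise distinct for every $i$.*

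*Proof.* By compactness, $U$ meets $\partial_\psi\Omega$ exactly when $U\cap\Omega$ has infinitely many $\psi$-types. Equivalently, for every $n$, some $n$ instances of $\psi$ generate at least $n$ atoms meeting $U\cap\Omega$. This proves (1) and the finiteness in (2).

If $\theta$ isolates a $\psi$-type within $\Omega$, then $b$ belongs to that $\psi$-type if and only if $\theta\wedge\psi(x,b)$ meets $\Omega$, if and only if $\theta\wedge\neg\psi(x,b)$ does not. So the $\psi$-type is definable.

For (3), suppose finitely many types have been chosen. Some type in $U\cap\partial_{\psi_{h-1}}\cdots\partial_{\psi_1}\Omega$ has a new $\psi_h$-type. Shrink $U$ around it to exclude the old $\psi_h$-types, and repeat with $\psi_{h-1},\dots,\psi_1$. ∎

## 3. Blocks

**Proposition 3.1.** *There are integers $r,N$, an indiscernible sequence $(w_j)_{j\in\mathbb Q}$, and sets $D_j\subseteq X$, sets $V_j$ and equivalence relations $E_{j,n}$ $(n<r)$ on $X$, all uniformly definable from $w_j$, with the properties below.*

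*Write $\le_j$ for $\le_{V_j}$. A **$j$-block** is a $V_j$-ladder in $D_j$ whose terms are pairwise inequivalent for each $E_{j,n}$. A finite $j$-block $u$ lies **between** $x$ and $x'$ if $(x,u,x')$ is a $V_j$-ladder.*

1. *Some infinite sequence is a $j$-block for all $j$.*
2. *For all $x,x'\in\bigcap_jD_j$ and $u\in X^N$, there are only finitely many $j$ such that $u$ is a $j$-block between $x$ and $x'$, while $x,x'$ are $\le_j$-incomparable.*

If a $j$-block lies between two $\le_j$-comparable points, then they are strictly comparable.

We obtain the proposition from a maximal configuration. For $e\in X^4$, let $\delta(e,y)$ say that $y$ separates the first two entries of $e$ and does not separate the last two. By Fact 2.1, fix $k$ such that $\{\delta(e_i,y)\}_i$ is $k$-inconsistent in both of these cases:

* $e_i=(x_{2i},x_{2i+1},x_{2i},x_{2i})$ for an indiscernible sequence $(x_i)$;
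* $e_i=\pi_{i-1}\pi_i$ for an indiscernible sequence of pairs $(\pi_i)$.

A *row* is any sequence $(e_i)$ for which $\{\delta(e_i,y)\}_i$ is $k$-inconsistent. Given $s$ rows $(e_{t,i})_i$ and a multi-index $j=(j_t)_{t<s}$, put
$$L_j=\{y:\delta(e_{t,j_t},y)\text{ for all }t<s\}.$$

The *middle pair* of a sequence $(a_i)_{i\in\mathbb Z}$ is $(a_0,a_1)$. Say that $y$ *cuts* the sequence if it separates $a_i$ and $a_l$ whenever $i\le0<l$.

An *$(s,r)$-configuration* consists of:

* $s$ infinite rows;
* $\mathbb Z$-indexed sequences $I_0,\dots,I_{r-1}$ in $X$, each indiscernible over the rows and the preceding sequences;
* an infinite sequence $(x_i)$ in $X$.

Let $W$ be the set of $y$ that cut every $I_n$. Let $U_n$ be the set of $y$ that cut $I_0,\dots,I_{n-1}$ and do not separate the middle pair of $I_n$. We require, for every $j$:

* **(a)** $(x_i)$ is an $(L_j\cap W)$-ladder;
* **(b)** for each $n<r$, any two terms of $(x_i)$ are separated by an element of $L_j\cap U_n$.

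All these conditions are type-definable.

**Lemma 3.2.** *For some $s,r$ there is an $(s,r)$-configuration but no $(s,r+1)$-configuration.*

*Proof.* Instability gives a $(0,0)$-configuration. In an $(s,0)$-configuration, choose an element of $L_j$ for each $j$ in a box of width $K$. These elements realize at least $(K/k)^s$ different $R$-types over $4sK$ points. So $s$ is bounded, by Sauer–Shelah. Take $s$ maximal, and suppose that $(s,r)$-configurations exist for all $r$.

By compactness we obtain rows, sequences $(I_n)_{n<\omega}$, and an indiscernible sequence $(x_i)$ satisfying (b) for all $n$. Choose $y^n_{j,i}\in L_j\cap U_n$ separating $x_{2i}$ and $x_{2i+1}$. These conditions survive passing to a subsequence in $n$. We may therefore assume that $\big(I_n,(y^n_{j,i})_{j,i}\big)_{n<\omega}$ is indiscernible.

By NIP, $R(\cdot,y^n_{j,i})$ has eventual values at the left and right ends of $I_m$. Call them $(\lambda,\rho)$ when $m<n$, and $(\lambda',\rho')$ when $m>n$. They depend only on $(j,i)$, and $\lambda\neq\rho$. Given $K$, choose a box of width $K$ of indices $(j,i)$ on which all four values are constant.

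*Case $\lambda'\ne\rho'$.* Let $\pi_n$ be the middle pair of $I_n$. For $j$ in the box and $1\le n\le K$, the set $L_j\cap\delta(\pi_{n-1}\pi_n,y)$ contains an element with different eventual values on $I_{K+1}$. As $I_{K+1}$ is indiscernible over the parameters of this set, it is a ladder for this set.

*Case $\lambda'=\rho'$.* By symmetry assume $\rho'\neq\rho$. Choose $u_m$ far enough to the right in $I_m$. Then, throughout the box, $R(u_m,y^n_{j,i})$ equals $\rho$ for $m<n$ and $\rho'$ for $m>n$. So for each $(j,i)$ in the box, $(u_{2m})_m$ is a ladder for the set of $y\in L_j$ that separate $x_{2i}$ and $x_{2i+1}$.

In both cases we have $s+1$ rows of length $K$, and one infinite sequence that is a ladder for all the associated intersections. Compactness gives an $(s+1,0)$-configuration, a contradiction. ∎

*Proof of Proposition 3.1.* Fix a configuration as in Lemma 3.2. We may assume that its rows are indexed by $\mathbb Q$ and are mutually indiscernible over $I_0,\dots,I_{r-1}$. Then boxes of the same width are conjugate over these sequences.

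**Step 1: a forbidden finite pattern.** Let $W^c$ and $U_n^c$ be the definable approximations of $W$ and $U_n$ that use only terms with indices in $[-c,c]$. Call a sequence *$c$-spoiled at $j$* if it satisfies (a) and (b) for $W^c$ and $U^c_n$, and each of its terms is separated from all the others by a single element of $L_j\cap W^c$.

We claim that for some $c$, no sequence of length $c$ is $c$-spoiled throughout a box of width $c$. Otherwise compactness gives a sequence $(x_i)_{i\in\mathbb Q}$ with these properties for $W$, $U_n$ and all $j$. We may take it indiscernible over the rows and the $I_n$.

Put $I_r=(x_i)_{i\in\mathbb Z}$. Witnesses for cuts inside $(0,1)$ cut $I_r$. For $0<i<1$, an element separating $x_i$ from all other terms does not separate $x_0$ and $x_1$. So $(x_i)_{0<i<1}$ completes an $(s,r+1)$-configuration, which is impossible.

Fix such a $c$. Let $E_{j,n}(x,x')$ say that no element of $L_j\cap U^c_n$ separates $x$ and $x'$.

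**Step 2: localization.** A *system of depth $d$* on a set of multi-indices consists of points $x_i$, bits $\alpha_i$, and tuples $y_{j,i},z_{j,i}$, for $i<d$ and $j$ in that set. Starting from $D_j^0=X$ and $V_j^0=L_j\cap W^c$, define
$$V_j^{i+1}=\{y\in V_j^i:R(x_i,y)=\alpha_i\},$$
$$D_j^{i+1}=\Big\{x\in D_j^i:\ R(x,y_{j,i})\ne\alpha_i,\ \ R(x,z_{j,i})=\alpha_i,\ \bigwedge_{n<r}\neg E_{j,n}(x,x_i)\Big\}.$$
We require
$$x_i\in D_j^i,\qquad y_{j,i}\in V_j^{i+1},\qquad z_{j,i}\in V_j^i\setminus V_j^{i+1}.$$
The $j$-blocks of the system are defined using $D_j^d$, $V_j^d$ and the $E_{j,n}$.

If $\alpha_i=\alpha_l=\alpha$, then
$$R(x_i,y_{j,l})=\alpha\iff i\le l,\qquad R(x_i,z_{j,l})=\alpha\iff i\ne l.$$
So the points $x_i$ with a given bit form a $c$-spoiled sequence. By Step 1, systems on $\mathbb Q^s$ have depth less than $2c$.

Take a system on $\mathbb Q^s$ of maximal depth $d$ among those for which some infinite sequence is a $j$-block for all $j$. Depth $0$ qualifies. Put $D_j=D_j^d$ and $V_j=V_j^d$. Let $w_j$ list the parameters of $D_j$, $V_j$ and the $E_{j,n}$.

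By compactness there is $K$ such that no system of depth $d+1$ on a box of width $K$ has a sequence of length $K$ that is a $j$-block throughout the box. Put $N=2(K+r)$.

Given $x,x'$ and $u\in X^N$, call $j$ *bad* if $x,x'\in D_j$ are $\le_j$-incomparable and $u$ is a $j$-block between them.

Suppose $j$ is bad. All witnesses of the ladder $(x,u,x')$ have value $0$ at one endpoint, which we call $x^0$, and value $1$ at the other endpoint $x^1$. Incomparability gives $z\in V_j$ with $R(x^0,z)=1$ and $R(x^1,z)=0$.

For some $\alpha$, we have $R(\cdot,z)=\alpha$ on at least $K+r$ terms of $u$. At most $r$ of these terms are equivalent to $x^\alpha$ under some $E_{j,n}$. Let $u'$ consist of $K$ of the others. One of the two extreme witnesses, call it $y$, has value $1-\alpha$ on all of $u$. Setting
$$x_d=x^\alpha,\quad\alpha_d=\alpha,\quad y_{j,d}=y,\quad z_{j,d}=z$$
extends the system at $j$, and $u'$ is a $j$-block of the extension.

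Colour each bad $j$ by $(x^\alpha,\alpha,u')$. There are at most $2^{N+2}$ colours, and no colour class contains a box of width $K$. By Fact 2.2 there is $K'$, independent of $x,x',u$, such that no box of width $K'$ is entirely bad.

**Step 3: the diagonal.** If $s=0$, there are no bad indices, and we take a constant sequence $(w_j)$. Assume $s>0$.

Call a tuple of multi-indices *increasing* if it is strictly increasing in each coordinate. By Fact 2.2 and compactness, we may replace the array $(w_j)_{j\in\mathbb Q^s}$ by one in which all increasing tuples of a given length have the same type. We can do this keeping the infinite common block and the property of $K'$. The diagonal of this array is indiscernible and satisfies (1).

Suppose that $h$ diagonal indices are bad for the same $x,x',u$. Every small cube around one of them contains an index that is not bad. Replace any subset of the $h$ indices by such nearby indices. The result is an increasing tuple, so it has the same type. Hence the formula expressing badness shatters $h$ of the $w_j$. By NIP, $h$ is bounded, which proves (2) for the diagonal. ∎

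## 4. Almost linear orders

Fix the data of Proposition 3.1. Fix a common bound $C\ge1$ for the following conditions, viewed as formulas in $w_j$:

* the condition in Proposition 3.1(2);
* $z$ is not between $x$ and $x'$ in the quasi-order $\le_j$;
* $x,x'$ are strictly $\le_j$-comparable and inequivalent for all $E_{j,n}$;
* $x,x'$ are not strictly $\le_j$-comparable;
* $x\le_jc$ and $x'\not\le_jc$.

We also take $C$ to be a bound for $c<_jx$, viewed as a formula in $(w_j,c)$.

**Proposition 4.1.** *For every $m$ there are $S\subseteq\mathbb Q$ of size $m$, a definable $D\subseteq X$, a definable function $\mu$ on $D$ with infinite image, and an integer $M\geq1$, such that the following holds. For each $x\in D$, every $x'\in D$ outside some $M$ fibres of $\mu$ is strictly $\le_j$-comparable with $x$ for all but at most $C$ indices $j\in S$.*

Let $A$ be a small model containing all the $w_j$. Let $(a_i)_{i\in\mathbb Q}$ be an $A$-indiscernible sequence that is a $j$-block for all $j$. Let $P$ be the set of realizations of $\operatorname{tp}(a_0/A)$.

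**Lemma 4.2.** *Suppose a $j$-block $u$ of length $n+n'$ lies between $x$ and $x'$, and let $z\in X$. Then a sub-block of length $n$ lies between $x$ and $z$, or a sub-block of length $n'$ lies between $z$ and $x'$. The new ladder has the same $\epsilon$.*

*Proof.* Write $u=(u_1,\dots,u_{n+n'})$, and let $y_0,\dots,y_{n+n'}$ be the witnesses. Suppose $n+1$ of them, $y_{i_0},\dots,y_{i_n}$, have value $1-\epsilon$ at $z$. Then they witness that $(x,u_{i_1},\dots,u_{i_n},z)$ is a ladder. Otherwise $n'+1$ of them have value $\epsilon$ at $z$, and the second alternative holds in the same way. ∎

For an open interval $J\subseteq\mathbb Q$, write $x\approx_n^Jx'$ if no $n$-tuple is a $j$-block between $x$ and $x'$ for infinitely many $j\in J$. We omit $J$ when it is $\mathbb Q$. This relation is reflexive and symmetric. It is type-definable over $A$ by Fact 2.1. By Lemma 4.2,
$$x\approx_n^Jz\approx_{n'}^Jx'\implies x\approx^J_{n+n'}x'.$$
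For $x\in P$ put $B_n(x)=\{z\in P:z\approx_nx\}$.

**Lemma 4.3.** *If $z\in B_n(a_0)$, then $z$ is between $a_{-1}$ and $a_1$ in $\le_j$ for all but at most $C$ indices $j$.*

*Proof.* Take $n+N$ terms of the sequence between $a_0$ and $a_1$, and apply Lemma 4.2. For all but finitely many $j$, some $N$ of these terms form a $j$-block between $z$ and $a_1$. By Proposition 3.1(2), for all but finitely many $j$ the points $z$ and $a_1$ are comparable, in the direction of the ladder $(a_i)$. Argue likewise for $a_{-1}$, and apply Fact 2.1. ∎

**Lemma 4.4.** *There is an $A$-definable function $\mu$ such that $\mu(P)$ is infinite and every $\mu(B_n(x))$ is finite.*

*Proof.* It suffices to find $n_0$ and finite collections $\Phi_n(x)$ of definable sets, for $n\geq n_0$ and $x\in P$, such that:

* $\Phi_n$ is equivariant under automorphisms over $A$;
* $\Phi_{n_0}(x')\subseteq\Phi_{n_0+n}(x)$ whenever $x'\in B_n(x)$;
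* some member of $\Phi_{n_0}(a_0)$ is not $A$-invariant.

Indeed, we then let $\mu(x)$ be the code of $\Phi_{n_0}(x)$. Its image is infinite because $A$ is a model. Assume that no such collections exist.

Let $H$ be given by Fact 2.3 for ladders with $2N+2$ terms. Fix a finite $F\subseteq\mathbb Q$ with
$$|F|>HC+2C\cdot2^{H(N+1)},$$
and put $\mathcal E=\{E_{j,n}:j\in F,\ n<r\}$. Call a global type *$E$-generic* if it lies in no $E$-class of the monster model.

**Step 1: generic types.** Choose $\mathcal E_0\subseteq\mathcal E$ maximal such that, for some $n_0$, some global type in $B_{n_0}(a_0)$ is generic for all members of $\mathcal E_0$. Let $\Omega_n(x)$ be the closed set of such generic types in $B_n(x)$. It is type-definable over $Ax$, and
$$x'\in B_{n'}(x)\implies\Omega_n(x')\subseteq\Omega_{n+n'}(x).$$

Suppose $E\in\mathcal E\setminus\mathcal E_0$. By compactness, each $\Omega_n(x)$ is covered by finitely many $E$-classes. No $E$-class meeting $P$ is $A$-invariant, because $a_0$ and $a_1$ are inequivalent. So the classes meeting $\Omega_n(x)$ would serve as $\Phi_n(x)$. Hence $\mathcal E_0=\mathcal E$.

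**Step 2: derivatives.** Let $\psi_j(x,y)$ be $R(x,y)\wedge y\in V_j$. For a word $\mathbf v$ in the alphabet $F$, let $\partial_{\mathbf v}$ apply the corresponding derivatives $\partial_{\psi_j}$ in order. Call $\mathbf v$ *live* if $\partial_{\mathbf v}\Omega_n(a_0)\neq\emptyset$ for some $n$. The empty word is live.

We claim that if $\mathbf v$ is live, then $\mathbf vj$ is live for all but at most $C$ letters $j$. Suppose not, and take $p\in\partial_{\mathbf v}\Omega_{n_0}(a_0)$ for a suitable $n_0$. Restricted to $F$, the conclusion of Lemma 4.3 is a first-order property of $z$, so it holds for $p$. Thus there is $j$ such that $\mathbf vj$ is not live and $p$ is between $a_{-1}$ and $a_1$ in $\le_j$.

Let $y\in V_j$ witness the cut of $(a_i)$ at $-2$. Let $y'$ be its image under an automorphism over $A$ sending each $a_i$ to $a_{i+4}$. Then exactly one of $y,y'$ lies in the $\psi_j$-type of $p$, so that $\psi_j$-type is not $A$-invariant. By Lemma 2.4, the $\psi_j$-types of $\partial_{\mathbf v}\Omega_n(x)$ would serve as $\Phi_n(x)$. This proves the claim.

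Consequently there is a live word $\mathbf v$ made of $H$ consecutive *rounds*, each containing all but at most $C$ letters of $F$. Fix $n$ with $\partial_{\mathbf v}\Omega_n(a_0)\ne\emptyset$.

**Step 3: a finite cover.** Call $z,z'$ *distant* if some $N$-tuple is a $j$-block between them for more than $2C$ indices $j\in F$.

We claim that $B_n(a_0)$ contains no infinite sequence of points that are pairwise distant and pairwise inequivalent for all members of $\mathcal E$. Otherwise it contains an $A$-indiscernible such sequence $(z_i)$. By Proposition 3.1(2), for more than $C$ indices $j$ the points $z_0,z_1$ are strictly $\le_j$-comparable and inequivalent for all the relations attached to $j$. By Fact 2.1 this holds for infinitely many $j\in\mathbb Q$. For these $j$, the whole sequence is a $j$-block. This contradicts $z_0\approx_{2n}z_{2n+1}$.

Take a maximal finite such sequence. Since the types in $\Omega_n(a_0)$ are generic, $\Omega_n(a_0)$ is covered by finitely many definable sets of the form
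$$U=\{x:x\text{ is not distant from }z\}.$$
Fix $z$ and $U$ such that $U$ meets $\partial_{\mathbf v}\Omega_n(a_0)$.

**Step 4: a tree.** Apply Lemma 2.4(3) to the last round of $\mathbf v$. We obtain two types in $U$ that survive the earlier rounds and, for each $j$ in the last round, an element of $V_j$ separating them. Shrink $U$ around each type so that these elements have constant values. Repeat in each piece with the preceding round.

After $H$ rounds we have $2^H$ definable subsets of $U$, each meeting $\Omega_n(a_0)$. By genericity we can choose a point of $P$ in each, so that these *leaves* are pairwise inequivalent for all members of $\mathcal E$.

At least $|F|-HC$ indices $j$ occur in every round. For each such $j$, Fact 2.3 gives a $j$-block of $2N+2$ leaves. By Lemma 4.2, some $N$ leaves then form a $j$-block between $z$ and a leaf. There are at most $2^{H(N+1)}$ choices for this $N$-tuple and this leaf, so one choice works for more than $2C$ indices. That leaf is distant from $z$, contrary to the definition of $U$. ∎

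*Proof of Proposition 4.1.* Take $\mu$ from Lemma 4.4. We first find an open interval $J$ and a type-definable $P'\subseteq P$, with $\mu(P')$ infinite, such that:

$(*)$ for no open subinterval $J'\subseteq J$ does $P'$ contain infinitely many pairwise $\approx_N^{J'}$-related points in distinct fibres.

Suppose there are no such $J$ and $P'$. Enumerate the open intervals with rational endpoints as $(J_k)$, and put $P_0=P$. Given $P_k$, the failure of $(*)$ provides $J'_k\subseteq J_k$ and $z_k$ such that
$$P_{k+1}=\{z\in P_k:z\approx_N^{J'_k}z_k\}$$
meets infinitely many fibres. By compactness, so does $\bigcap_kP_k$. Any two points of this intersection are $\approx_{2N}^{J_k'}$-related for all $k$. Every open interval contains some $J'_k$, so by Fact 2.1 they are $\approx_{2N}$-related. This contradicts Lemma 4.4.

Now choose $S\subseteq J$ of size $m$. Call two points *adjacent* if they fail to be strictly $\le_j$-comparable for more than $C$ indices $j\in S$. A *clique* is a set of pairwise adjacent points in distinct fibres.

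Suppose $P'$ contains an infinite clique. Then it contains an $A$-indiscernible one, $(z_i)$. By $(*)$ and Proposition 3.1(2), every open subinterval of $J$ contains an index for which $z_0,z_1$ are strictly comparable. By Fact 2.1, at most $C$ indices in $J$ fail to have this property. This contradicts adjacency.

By compactness, cliques have bounded size in some definable subset of $X$ that contains $P'$ and on which $\mu$ is defined. In that set, choose a clique, possibly empty, that is maximal among those whose common neighbours meet infinitely many fibres. Let $D$ consist of these common neighbours, with the fibres of the clique removed. By maximality, the neighbours in $D$ of any $x\in D$ meet finitely many fibres. Compactness gives a uniform bound $M$. ∎

## 5. Pruning and nearness

Let $S,D,\mu,M$ satisfy the conclusion of Proposition 4.1. That conclusion persists when $S$ is shrunk. From now on, *type* means global type in $D$, points lie in $D$, and indices lie in $S$.

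We write $p\le_jc$ when $(x\le_jc)\in p$, and similarly for other relations. A point $c$ is *exceptional* for $p$ if $p$ and $c$ fail to be strictly comparable for more than $C$ indices. Since $p$ is finitely satisfiable in $D$, its exceptional points lie in at most $M$ fibres.

For types $p,q$, write $p<_jq$ if $p\le_jc<_jq$ for some point $c$. A set of types is *flat* if it contains no $p,q$ with $p<_jq$ for any $j$.

**Lemma 5.1.** *Let $Z$ be a nonempty definable closed set of types.*

1. *There is a nonempty flat definable closed $Z^\flat\subseteq Z$. The construction is uniform in definable families.*
2. *Given $j,k$, there is a definable closed $Z'\subseteq Z$ containing no $p,q$ with $p<_jq$ and $q<_kp$. Moreover, every set $\{x:c<_jx\le_kc'\}$ that meets $Z$ also meets $Z'$.*

*Proof.* Let $\mathcal F$ be a definable family of subsets of $D$, with $D\in\mathcal F$. Let $\mathcal F^+$ consist of the members that meet $Z$. Call a definable set $U$ *negligible* if
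$$\forall F\in\mathcal F^+\ \exists F'\in\mathcal F^+\quad F'\subseteq F\ \text{ and }\ F'\cap U\cap Z=\emptyset .$$
The negligible sets form an ideal, and membership in this ideal is definable. It contains all definable sets disjoint from $Z$, and no member of $\mathcal F^+$. So the types that avoid all negligible sets form a definable closed subset of $Z$ meeting every member of $\mathcal F^+$.

Suppose that $F_0\in\mathcal F^+$ is disjoint from $U$, and that every member of $\mathcal F$ meeting $U$ contains $F_0$. Then $U$ is negligible: take $F'=F$ or $F'=F_0$.

For (2), let $\mathcal F$ consist of $D$ and the sets $\{c<_jx\le_kc'\}$. Suppose that $p\le_jc<_jq$ and $q\le_kc'<_kp$, with $q\in Z$. By transitivity, the preceding observation applies to
$$F_0=\{c<_jx\le_kc'\},\qquad U=\{c'<_kx\le_jc\}.$$
So $p$ is removed.

For (1), let $\mathcal F$ consist of $D$ and the sets $\{x\le_jc\}$. The observation applies to $F_0=\{x\le_jc\}$ and $U=\{c<_jx\}$ whenever $F_0$ meets $Z$. So no pair $p<_jq$ remains. Do this for each $j$ in turn. ∎

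For a type $p$ and a nonempty flat definable closed set $Z$, put
$$\sigma_p(c)=\{j:p\le_jc\},\qquad\sigma_Z(c)=\bigcup_{p\in Z}\sigma_p(c).$$
For objects $\xi,\eta$ of either kind, write $\xi\preceq_t\eta$ if
$$|\sigma_\eta(c)\setminus\sigma_\xi(c)|\le tC\quad\text{for all $c$ outside at most $tM$ fibres.}$$
Write $\xi\sim_t\eta$ if $\xi\preceq_t\eta\preceq_t\xi$. We have:

* **(N1)** If $\xi\preceq_t\eta\preceq_u\zeta$, then $\xi\preceq_{t+u}\zeta$.
* **(N2)** If $q<_jp$ for at most $n$ indices $j$, then $p\preceq_{n+1}q$.
* **(N3)** If $Z$ is flat and $p\in Z$, then $p\sim_1Z$.

(N1) is immediate. For the other two, let $c$ be non-exceptional for $p$. Outside a set of at most $C$ indices, depending only on $p$ and $c$, the condition $j\in\sigma_q(c)\setminus\sigma_p(c)$ implies $q\le_jc<_jp$.

A failure of $\preceq_t$ is witnessed by $tM+1$ points. So $\preceq_t$ is a closed relation on types, and it is definable on any definable family of closed sets. For the same reason, $\{p:p\sim_tZ\}$ is a type-definable closed set.

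Call $p$ *wide outside $S_0$* if the following holds: every Boolean combination of formulas $x\le_jc$, with $j\notin S_0$, that belongs to $p$ meets more than $|S|M$ fibres. These types form a type-definable closed set. Call $p$ *$t$-wide* if it is wide outside some set of at most $t$ indices. A type lying in no fibre is $0$-wide.

The *$j$-type* of $p$ is $\{c:p\le_jc\}$. Write $p\lhd_jq$ if the $j$-type of $p$ is not contained in that of $q$. We use this notation for points as well. If $p\lhd_jq\lhd_jp'$, then $q$ contains a formula $x\not\le_je\wedge x\le_je'$ all of whose realizations $c$ satisfy $p\lhd_jc\lhd_jp'$.

**Lemma 5.2.** *Let $p\sim_up'$ and $G\subseteq S$. Suppose that the points $c$ satisfying $p\lhd_jc\lhd_jp'$ for all $j\in G$ meet more than $(u+1)M$ fibres. Then all but at most $C$ elements of $G$ lie in a set of size at most $uC$ that is a union of at most $C$ convex subsets of $S$. In particular, $|G|\le(u+1)C$.*

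*Proof.* Choose such a point $c$ that is not exceptional for $p$ and satisfies $|\sigma_p(c)\setminus\sigma_{p'}(c)|\le uC$. For $j\in G$ we have $c\not\le_jp$ and $p'\not\le_jc$. So all but at most $C$ elements of $G$ lie in $\sigma_p(c)\setminus\sigma_{p'}(c)$. Since $S$ is finite, this set is unchanged when $p,p'$ are replaced by suitable points. By the choice of $C$, it is a union of at most $C$ convex sets. ∎

## 6. The linear order

Put $(c,c']=\{x:c<_jx\le_jc'\text{ for all }j\in S\}$. A closed set $Z$ is *long* if for every $n$ there are $c_0,\dots,c_n$ in distinct fibres such that each $(c_i,c_{i+1}]$ meets $Z$.

**Proposition 6.1.** *For every $t$ there is $m(t)$, depending only on $t$ and $C$, with the following property. Let $|S|\ge m(t)$, and let $Z$ be a long definable closed set satisfying one of these conditions:*

* $(\alpha)$ *the intersection of $Z$ with each fibre is flat;*
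* $(\beta)$ *every $p\in Z$ satisfies $p\sim_tq$ for some $t$-wide type $q$.*

*Then some definable subset of $X^2$ carries a definable linear quasi-order with infinitely many classes.*

*Proof.* Set
$$h=4C+2,\qquad t^*=t+7+6h,\qquad f=h+(2t^*+3)C+1,$$
$$m_1=t+f(2t^*C+1),\qquad m(t)=C(m_1+C).$$
Both $(\alpha)$ and $(\beta)$ persist when $S$ and $Z$ are shrunk.

**Step 1: a strip.** By compactness there is a sequence $(c_i)_{i\in\mathbb R}$ in distinct fibres, indiscernible over all the parameters in use, such that $(c_i,c_{i'}]$ meets $Z$ whenever $i<i'$. A type $p$ has *lower* and *upper cuts*
$$\lambda_j(p)=\sup\{i:c_i<_jp\}\ \le\ \upsilon_j(p)=\inf\{i:p\le_jc_i\}.$$
Among the types in $Z$ all of whose cuts are finite, choose $p$ with the largest number of distinct values among its $2|S|$ cuts.

There are at most $C$ distinct lower cuts. Indeed, given distinct $\lambda_{j_1}(p),\dots,\lambda_{j_e}(p)$, choose each $i_l$ just below or just above $\lambda_{j_l}(p)$. All these choices give the same type of $(w_{j_l},c_{i_l})_{l\le e}$. So the formula $c<_jx$ shatters $e$ pairs.

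Hence at least $m_1+C$ indices share a lower cut $\lambda$. At most $C$ of them have $\upsilon_j(p)>\lambda$, since otherwise infinitely many $c_i$ would be exceptional for $p$. So there is a set $S'$ of $m_1$ indices whose two cuts both equal $\lambda$.

Surround the distinct cuts of $p$ by pairwise disjoint closed intervals, with the cuts in their interiors. Intersect $Z$ with the finitely many formulas of $p$ that describe, for each $\le_j$, its position relative to the $c_i$ at the endpoints of these intervals. Each cut of a remaining type lies in the same interval as the corresponding cut of $p$. By maximality, its cuts within any one interval coincide.

Replace $S$ by $S'$, and let $I$ be the interval around $\lambda$. Every $q\in Z$ now has a single *height* in $I$, equal to all its cuts. Every interior point of $I$ is a height. To see this, apply to $p$ automorphisms that move the $c_i$ by order automorphisms of $\mathbb R$ supported in $I$.

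**Step 2: an edge.** Apply Lemma 5.1(2) successively to all pairs $j,k$. At each stage the heights remain dense in $I$. Indeed, for $i<i'$ in $I$, the set $\{c_i<_jx\le_kc_{i'}\}$ continues to meet $Z$, and its types in $Z$ have heights in $[i,i']$. At the end, (N2) shows that any $p,q\in Z$ satisfy $p\preceq_1q$ or $q\preceq_1p$.

Let $B\subseteq X^2$ be the definable set of pairs $b=(c,c')$ such that $(c,c']$ meets $Z$. Put $Z_b=(Z\cap(c,c'])^\flat$. We write $b$ for $Z_b$ when using $\sigma$, $\preceq$ and $\sim$. By (N1) and (N3), any two elements of $B$ are $\preceq_3$-comparable.

Successive disjoint subintervals of $I$ give a sequence $(b_n)_{n<\omega}$ in $B$ such that:

$(\dagger)$ for $n<n'$, the points $c$ with $\sigma_{b_n}(c)=S$ and $\sigma_{b_{n'}}(c)=\emptyset$ meet infinitely many fibres.

We may assume that $(b_n)$ is indiscernible over a small model $A'$ containing all the parameters in use. Let $Q$ be the set of realizations of $\operatorname{tp}(b_0/A')$.

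**Step 3: marks.** We find an $A'$-definable function $\nu$ on $Q$ such that:

* **(i)** $\nu$ takes finitely many values on $\{b\in Q:b\sim_6b_0\}$;
* **(ii)** if $b\in Q$ and $b\preceq_3b_0$, then $\nu(b)\ne\nu(b_1)$.

*Case 1: no $t$-wide type $q$ satisfies $q\sim_{t+7}b_0$.* Then $(\beta)$ fails, so $(\alpha)$ holds. Every type in the closed set $\{q:q\sim_7b_0\}$ lies in a fibre, so finitely many fibres cover this set.

Let $\nu(b)$ code the finite nonempty set of fibres that meet $Z_b$. Then (i) holds by (N1) and (N3). If $\nu(b)=\nu(b_1)$, then $Z_b$ and $Z_{b_1}$ meet a common fibre, so $(\alpha)$ gives $b_1\preceq_3b$. If also $b\preceq_3b_0$, then $b_1\preceq_6b_0$. This contradicts $(\dagger)$, since $|S|>6C$.

*Case 2: some $q\sim_{t+7}b_0$ is wide outside a set $S_0$ with $|S_0|\le t$.* Let $\Omega_u(b)$ be the set of types $q\sim_ub$ that are wide outside $S_0$. It is type-definable over $A'b$. Choose $F\subseteq S\setminus S_0$ of size $f$, with at least $2t^*C$ elements of $S$ strictly between any two of its members.

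Let $\partial_j$ now denote the derivative for $x\le_jc$, and put $t_l=t+7+6l$. Take the largest $l\le h$ for which there are distinct $j_1,\dots,j_l\in F$ with
$$\partial\,\Omega_{t_l}(b_0)\neq\emptyset,\qquad\text{where }\partial=\partial_{j_l}\cdots\partial_{j_1}.$$

We claim that $l<h$. Otherwise Lemma 2.4(3) and Ramsey's theorem give $p,q,p'\in\Omega_{t^*}(b_0)$ and $G\subseteq F$ of size $2C+1$ such that $p\lhd_jq\lhd_jp'$ for all $j\in G$. Since $q$ is wide outside $S_0$ and $|S|\ge2t^*+1$, Lemma 5.2 applies with $u=2t^*$. Thus $C+1$ members of $F$ lie in a union of at most $C$ convex sets of total size at most $2t^*C$. This contradicts the spacing of $F$.

Put $F'=F\setminus\{j_1,\dots,j_l\}$. By the maximality of $l$ and Lemma 2.4(2), for each $j\in F'$ the set $\partial\Omega_{t_l+6}(b_0)$ has finitely many $j$-types, all definable. Let $\nu(b)$ code the finite nonempty set of tuples
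$$(\text{$j$-type of }q)_{j\in F'},\qquad q\in\partial\Omega_{t_l}(b).$$
If $b\sim_6b_0$, then $\partial\Omega_{t_l}(b)\subseteq\partial\Omega_{t_l+6}(b_0)$. This proves (i).

Suppose (ii) fails. Then there are types $p\preceq_{t^*+3}b_0$ and $q\sim_{t^*}b_1$ with the same $j$-type for every $j\in F'$. By $(\dagger)$, some point $c$ satisfies
$$|S\setminus\sigma_p(c)|\le(t^*+3)C,\qquad|\sigma_q(c)|\le t^*C.$$
Hence $|F'|\le(2t^*+3)C$, contrary to the choice of $f$.

**Step 4: counting.** By compactness there are an integer $k$ and an $A'$-definable set $B'$, with $Q\subseteq B'\subseteq B$, such that:

* $\nu$ is defined on $B'$, and (ii) holds for $b\in B'$;
* $\nu$ takes at most $k$ values on $\{b'\in B':b'\sim_6b_0\}$.

The last statement is a first-order property of $b_0$. After shrinking $B'$ once more, it holds with any $b\in B'$ in place of $b_0$.

For $b\in B'$ put
$$\Lambda(b)=\{\nu(b'):b'\in B',\ b'\preceq_3b\}.$$
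Suppose $b\preceq_3\tilde b$. If $b'\preceq_3b$ and $b'\not\preceq_3\tilde b$, then $\tilde b\preceq_3b'$, and so $b'\sim_6b$. Therefore $|\Lambda(b)\setminus\Lambda(\tilde b)|\le k$.

Thus, for any two of the sets $\Lambda(b)$, one of the two differences has at most $k$ elements. It follows that
$$b\sqsubseteq\tilde b\iff|\Lambda(b)\setminus\Lambda(\tilde b)|\le|\Lambda(\tilde b)\setminus\Lambda(b)|$$
is a definable total relation. Whenever it holds, the first of the two cardinalities is at most $k$. The relation is therefore transitive, because any three sets satisfy, in $\mathbb N\cup\{\infty\}$,
$$|\Lambda_1\setminus\Lambda_2|+|\Lambda_2\setminus\Lambda_3|+|\Lambda_3\setminus\Lambda_1|=|\Lambda_2\setminus\Lambda_1|+|\Lambda_3\setminus\Lambda_2|+|\Lambda_1\setminus\Lambda_3| .$$

Finally, by (ii) and indiscernibility, $\nu(b_{n+1}),\dots,\nu(b_{n'})$ are distinct elements of $\Lambda(b_{n'})\setminus\Lambda(b_n)$. So $b_n\sqsubset b_{n'}$ whenever $n'-n>k$, and there are infinitely many classes. ∎

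### Proof of the Theorem

Put
$$m_0=m(0),\qquad u=m_0+2,\qquad t=2(2u+5)C.$$
Apply Proposition 4.1 with $m=2m(t)+C$.

Take a $\mathbb Z$-indexed sequence in $D$, with terms in distinct fibres, indiscernible over all the parameters in use. It is strictly monotone for all but at most $C$ indices in $S$. After reversing it if necessary and shrinking $S$, we have $|S|\ge m(t)$, and the sequence is strictly increasing for all $j\in S$. By compactness we obtain $(c_n)_{n<\omega}$ in distinct fibres such that every $(c_n,c_{n+1}]$ meets infinitely many fibres.

For $v=(c,c')$ and a fibre $\mu^{-1}(a)$ meeting $(c,c']$, put
$$Z_{a,v}=\big(\mu^{-1}(a)\cap(c,c']\big)^\flat .$$
This is a definable family of flat closed sets.

Fix $n$ and let $v=(c_n,c_{n+1})$. Choose types $q_i\in Z_{a_i,v}$ for infinitely many distinct values $a_i$ of $\mu$. By Ramsey's theorem, we may assume that for each $j$, the truth values of $q_i<_jq_l$ and of $q_l<_jq_i$ do not depend on the pair $i<l$.

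**Case 1: for some $n$, one of these two relations holds for at least $m_0$ indices.** Shrink $S$ to these indices, and let $Z$ be the closure of $\bigcup_aZ_{a,v}$. Fibres are clopen, so $(\alpha)$ holds.

The set $Z$ contains arbitrarily long sequences of types that lie in distinct fibres and increase for every $<_j$. Replace every second type by a point of its fibre satisfying the formulas that witness these inequalities. This shows that $Z$ is long. So Proposition 6.1 applies, with $0$ in place of $t$.

**Case 2: otherwise.** For every $n$, (N2) shows that the $q_i$ are pairwise $\sim_{m_0}$-related. Hence the sets $Z_{a_i,v}$ are pairwise $\sim_u$-related.

Let $K$ be a sufficiently large integer. Let $Z$ be the closure of the union of all $Z_{a,v}$ that are $\sim_u$-related to $Z_{a',v}$ for at least $K$ values of $a'$. Then $Z$ is definable. It meets every $(c_n,c_{n+1}]$, so it is long.

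We verify $(\beta)$. The types that are $\sim_t$-related to a $t$-wide type form a closed set, by compactness. So it suffices to treat a type $p$ in one of the chosen sets $Z_{a,v}$. Such a $p$ is $\sim_{u+2}$-related to $K$ types in distinct fibres.

By Ramsey's theorem and the choice of $K$, we find among these types $p_1,\dots,p_e$, with $e>(|S|+2u+5)M+2$, such that each index $j$ satisfies one of the following:

* all the $p_i$ have the same $j$-type;
* $p_i\lhd_jp_l$ for all $i<l$;
* $p_l\lhd_jp_i$ for all $i<l$.

We have $p_1\sim_{2u+4}p_e$. Apply Lemma 5.2, using points in the fibres of $p_2,\dots,p_{e-1}$. It shows that each of the last two alternatives holds for at most $(2u+5)C$ indices. So outside a set of at most $t$ indices, all the $p_i$ have the same $j$-types. They lie in more than $|S|M$ fibres, so $p_1$ is $t$-wide. Since $p\sim_tp_1$, condition $(\beta)$ holds, and Proposition 6.1 applies.

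In both cases we obtain a definable linear quasi-order with infinitely many classes on a definable subset of $X^2$. Making the complement a least class gives a definable map $g$ from $X^2$ onto an infinite definable linear order.

The reduction to $X$ is standard (compare [J, Proposition 5.2]). If some $g(x,X)$ is infinite, pull the order back along $g(x,\cdot)$. Otherwise the sets $g(x,X)$ have bounded finite size, by compactness. Then, for some $i$, the map sending $x$ to the $i$-th element of $g(x,X)$, or to its last element if it has fewer than $i$, has infinite image. Pull the order back along this map. ∎
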